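\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\am}[1]{[\![#1]\!]}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\NS}{\mathrm{NS}}

\title{Coassociative Submanifolds of Large Degree\\ in Compact $G_{2}$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A hypersurface of a $G_2$-manifold carries a natural almost complex structure.
We prove that if a compact hypersurface has an integral symplectic form compatible with this
structure, then every large multiple of the dual homology class is represented by a compact
embedded coassociative submanifold. These submanifolds are perturbations of Donaldson's
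symplectic divisors, and no symmetry or integrability is required.
We also determine which smooth nondegenerate currents on the hypersurface are limits of
coassociative submanifolds converging to it.
As a consequence, every twisted connected sum with a long neck contains, for one fixed metric
of holonomy $G_2$, infinitely many pairwise non-homeomorphic compact coassociative submanifolds.
\end{abstract}

\section{Introduction}

The proposal of Strominger, Yau and Zaslow \cite{SYZ} has a counterpart in $G_2$ geometry
\cite{GYZ}, in which a compact $G_2$-manifold is to be understood through the moduli spaces of
its compact coassociative submanifolds. Any such program needs a supply of these submanifolds.
On a projective manifold, the theorems of Kodaira and Bertini provide a smooth divisor in every
large multiple of an ample class. Coassociative submanifolds are defined by a nonlinear P.D.E.
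whose coefficients, on a compact manifold of holonomy $G_2$, are not known explicitly.
The purpose of this paper is to prove an existence theorem of Kodaira--Bertini type for them.

In non-compact spaces, many examples have been found by imposing symmetry.
This was done by Harvey and Lawson \cite{HL} in $\mathbb{R}^7$, and by Kawai \cite{Kawai} in
the Bryant--Salamon manifold $\Lambda^2_-S^4$ \cite{BS}, with the aim of finding local models
for the compact case. Karigiannis and Lotay \cite{KL} described coassociative fibrations of the
Bryant--Salamon manifolds.
In compact manifolds of holonomy $G_2$, Joyce \cite{Joyce} obtained examples as fixed loci of
involutions. Further examples were obtained by perturbation or gluing by
Kovalev and Nordstr\"om \cite{KN}, Lotay \cite{Lotay} and Gutwein \cite{Gutwein}.
Englebert \cite{Englebert} constructed the $K3$ fibrations proposed by Kovalev \cite{KovFib}.
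In the perturbative constructions one fixes a model submanifold and then lets the ambient metric
degenerate until the model is accurate enough. For a given metric, they therefore guarantee
only finitely many families. To our knowledge, no compact manifold of holonomy $G_2$ was known to
contain compact coassociative submanifolds of infinitely many topological types.

Here we fix the $G_2$-structure and let the submanifold become complicated.
Let $\varphi$ be a closed $G_2$-structure on a 7-manifold $Y$. By a \emph{hypersurface} we always
mean a compact connected embedded hypersurface $H\subset Y$ without boundary, together with a unit
normal field. It has an induced almost complex structure $J$. We call a closed positive
$(1,1)$-form $\sigma$ on $(H,J)$ an \emph{almost K\"ahler form}. If $[\sigma]$ is also integral,
we call $(H,\sigma)$ a \emph{polarized hypersurface}. Our main result is the following.

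\begin{thm}\label{main}
Let $(H,\sigma)$ be a polarized hypersurface in a manifold $Y$ with a closed $G_2$-structure.
For every sufficiently large integer $k$, there is a compact connected embedded coassociative
submanifold $N_k\subset Y$ with the following properties.
\begin{enumerate}
\item $N_k$ is isotopic to a symplectic submanifold of $H$ which is Poincar\'e dual to $k[\sigma]$.
We have $\pi_1(N_k)\cong\pi_1(H)$ and
\begin{align}\label{bplus}
b_+(N_k)=\frac{k^3}{3}\int_H\sigma^3+\frac{k}{6}\int_H c_2(H)\cup[\sigma]+b_1(H)-1 .
\end{align}
\item There is a constant $C$ such that the Hausdorff distance between $N_k$ and $H$ is at most
$Ck^{-1/2}$, and for every $4$-form $\Theta$ on $Y$,
\begin{align*}
\left|\frac1k\int_{N_k}\Theta-\int_H\sigma\wedge\Theta\right|\le Ck^{-1/2}\sup|d\Theta| .
\end{align*}
\end{enumerate}
\end{thm}

The structure $J$ need not be integrable, and $N_k$ is not required to lie in $H$.
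By McLean's theorem \cite{McLean}, $N_k$ moves in a smooth moduli space whose dimension is
(\ref{bplus}).

We show in Proposition \ref{stability} that polarized hypersurfaces persist under deformations of
$\varphi$, subject only to a necessary cohomological condition. This allows us to find them in the
twisted connected sums of \cite{Kovalev,CHNP} and in the extra-twisted connected sums of \cite{CGN}.

\begin{thm}[Twisted connected sums]\label{tcs}
Let $(Y_T,\varphi_T)$ be a compact manifold of holonomy $G_2$ obtained as a twisted or
extra-twisted connected sum with neck length $T$. If $T$ is sufficiently large, then
$(Y_T,\varphi_T)$ contains a polarized hypersurface. Hence it contains infinitely many pairwise
non-homeomorphic compact connected embedded coassociative submanifolds, whose volumes and the
dimensions of whose moduli spaces tend to infinity.
The same holds for all torsion-free $G_2$-structures on $Y_T$ in a $C^3$-neighbourhood of $\varphi_T$.
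\end{thm}

The hypothesis of Theorem \ref{main} is the right one for its conclusion. To state this, set
\[
\NS(H)=\{c\in H^2(H;\mathbb{Q})\ ;\ c\cup[\varphi|_H]=0\in H^5(H;\mathbb{R})\}.
\]

\begin{thm}[Limit currents]\label{limits}
Let $H$ be a hypersurface in a manifold $Y$ with a closed $G_2$-structure, and let $\sigma$ be a
smooth nondegenerate $2$-form on $H$. The following are equivalent.
\begin{enumerate}
\item There are compact coassociative submanifolds $N_j$ converging to $H$ in the Hausdorff
distance, and numbers $c_j>0$, such that $c_j\int_{N_j}\Theta\to\int_H\sigma\wedge\Theta$ for every
$4$-form $\Theta$ on $Y$.
\item $\sigma$ is an almost K\"ahler form and $[\sigma]$ lies in the real span of $\NS(H)$.
\end{enumerate}
\end{thm}

This is an analogue of Demailly's approximation of positive $(1,1)$-currents by divisors
\cite{Demailly}. We do not know whether every compact manifold of holonomy $G_2$ contains a polarized
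hypersurface. The complete manifold $\Lambda^2_-S^4$ contains none, while its analogue over a
compact hyperbolic 4-manifold contains many (Section \ref{sec BS}).

The proof of Theorem \ref{main} starts from Donaldson's symplectic divisor $Z\subset H$ of degree
$k$ \cite{Donaldson}, which is coassociative up to an error of order $k^{-1/2}$.
This is not enough for a direct use of the implicit function theorem. On the scale at which $Z$
has bounded geometry, its diameter is of order $k^{1/2}$, and one must expect to lose this factor
in inverting the linearized equation. We avoid the loss by estimating primitives of the error.
A local form of the Lefschetz hyperplane theorem allows us to compare 1-forms on $Z$ with 1-forms on
$H$. The identity $\sigma\wedge\varphi|_H=0$ then shows that the error has a small primitive.
Finally, the pointwise Hodge index theorem on $H$ leads to an estimate of $d\lambda$ by its self-dual
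part, in a norm of $L^{8/7}$ type, for 1-forms $\lambda$ on $Z$ and uniformly in $k$.

The idea of inheriting $L^p$ estimates from an averaged operator comes from homogenization theory
\cite{AL}. The identity $\|d^+\lambda\|_{L^2}=\|d^-\lambda\|_{L^2}$, which we use in a localized form,
was exploited for $p$ near $2$ by Donaldson and Sullivan \cite{DS}.
Other borrowed arguments are credited where they appear.

Section 2 recalls the facts we need about $G_2$ geometry and Donaldson's construction.
Section 3 treats almost K\"ahler hypersurfaces and their deformations.
In Section 4, we compare a Donaldson divisor with the hypersurface containing it.
In Section 5, we establish the uniform estimate and prove Theorem \ref{main}.
Theorems \ref{tcs} and \ref{limits} are proved in Section 6.
Two technical lemmas are proved in the appendices.

\section{Preliminaries}

\begin{definition}
Let $\omega_0$ and $\Omega_0$ be the standard K\"ahler form and holomorphic volume form of
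$\mathbb{C}^3$. On $\mathbb{R}^7=\mathbb{R}\oplus\mathbb{C}^3$, set
\begin{align*}
\varphi_0=dt\wedge\omega_0+\mathrm{Re}\,\Omega_0,\qquad\mbox{so that}\qquad
*\varphi_0=\tfrac12\omega_0^2-dt\wedge\mathrm{Im}\,\Omega_0 .
\end{align*}
A {\bf $G_2$-structure} on a 7-manifold $Y$ is a smooth 3-form $\varphi$ which is linearly equivalent
to $\varphi_0$ at each point. It determines a metric $g$ and an orientation. It is {\bf closed} if
$d\varphi=0$, and {\bf torsion-free} if also $d*\varphi=0$.
A 4-plane or a 4-dimensional submanifold is {\bf coassociative} if $\varphi$ vanishes on it.
\end{definition}

\begin{lem}[\cite{HL,McLean}]\label{linear}
A coassociative plane $P\subset\mathbb{R}^7$ has an orientation for which $*\varphi_0|_P=\vol_P$.
The map $v\mapsto i(v)\varphi_0|_P$ vanishes on $P$ and takes $P^\perp$ isomorphically onto
$\Lambda^2_+P^*$. Complex planes in $\mathbb{C}^3$, with their complex orientation, are coassociative.
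\end{lem}

With the opposite orientation convention, used in \cite{BS,Kawai}, one obtains $\Lambda^2_-$ here.
We write $F^\pm$ for the self-dual and anti-self-dual parts of a 2-form $F$ in dimension four,
and $d^\pm\lambda=(d\lambda)^\pm$.

The group $G_2$ is transitive on $S^6$ with stabilizer ${\rm SU}(3)$. Hence a hypersurface $H$ with
unit normal $\nu$ has an ${\rm SU}(3)$-structure $(J,\omega,\Omega=\rho+i\hat\rho)$, where
\begin{align*}
\omega=i(\nu)\varphi|_H=g(J\cdot,\cdot),\qquad \rho=\varphi|_H ,
\end{align*}
and $\Omega$ has type $(3,0)$. We orient $H$ by $J$.
A real 2-form $\sigma$ has type $(1,1)$ if and only if $\sigma\wedge\rho=0$. It is then called
positive if $\sigma(v,Jv)>0$ for $v\neq0$.
From now on $\varphi$ is closed, so that $d\rho=0$. The forms $\omega$ and $\hat\rho$ need not be
closed. When $\sigma$ is almost K\"ahler, $(\sigma,\rho)$ is a Type IIA structure in the sense of
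\cite{FPPZ}.

\subsection{Donaldson's construction}

Let $(H,\sigma)$ be polarized. Choose a Hermitian line bundle $L\to H$ with a unitary connection of
curvature $-2\pi i\sigma$. We quote Donaldson's theorem \cite{Donaldson} with the bounds on all
derivatives given by Auroux \cite[Theorem 1.1 and Definition 2.2]{Auroux}.

\begin{thm}[\cite{Donaldson,Auroux}]\label{don}
There are constants $\eta>0$ and $C_0,C_1,\dots\geq1$ such that, for every large $k$, the bundle $L^k$
has a smooth section $s$ with the following properties, where norms are taken with respect to $kg$.
\begin{enumerate}
\item $|\nabla^js|\le C_j$ and $|\nabla^j\bar\partial s|\le C_jk^{-1/2}$ for all $j\geq0$.
\item Wherever $|s|\le\eta$, the map $\nabla s:TH\to L^k$ has a right inverse of norm at most $1/\eta$.
\end{enumerate}
\end{thm}

For large $k$, the zero set $Z$ of $s$ is a symplectic submanifold Poincar\'e dual to $k[\sigma]$.
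It is connected and $\pi_1(Z)\cong\pi_1(H)$, by the Lefschetz theorem in \cite{Donaldson}.

\section{Geometry of almost K\"ahler hypersurfaces}

In this section, $\sigma$ is an almost K\"ahler form on a hypersurface $H$.

\subsection{An elliptic estimate}

Set $E=TY|_H$, and write $\kappa_v=i(v)\varphi|_H$ for $v\in E$. Then $\kappa_\nu=\omega$, and the forms
$\kappa_v$ with $v\in TH$ are exactly the real forms of type $(2,0)+(0,2)$.
Define a bundle map $\Pi:\Lambda^2T^*H\to E$ by
\begin{align*}
g(\Pi F,v)\,\vol_H=F\wedge\kappa_v\wedge\sigma .
\end{align*}

\begin{lem}\label{elliptic}
The operator $D\xi=(\Pi d\xi,d^*\xi)$ on $1$-forms has injective symbol, and its kernel is the space
of harmonic $1$-forms. For $1<q<\infty$ there is a constant $C$ such that
\begin{align}\label{ambient}
\|d\xi\|_{L^q(H)}\le C\|\Pi d\xi\|_{L^q(H)}\qquad\mbox{for all }\xi\in\Omega^1(H).
\end{align}
\end{lem}

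\begin{proof}
We claim that $\Pi F=0$ and $F\neq0$ imply $F\wedge F\wedge\sigma<0$.
Taking $v\in TH$ shows that $F$ has type $(1,1)$. On real $(1,1)$-forms, the bilinear form
$F\wedge F'\wedge\sigma$ is positive on $\sigma$ and negative definite on the $\sigma$-primitive forms.
So it has signature $(1,8)$. It is positive on $\omega$, and taking $v=\nu$ shows that $F$ is orthogonal
to $\omega$. The claim follows.

A decomposable form $F=\zeta\wedge\xi$ satisfies $F\wedge F=0$. Thus $\Pi(\zeta\wedge\xi)=0$ forces
$\zeta\wedge\xi=0$, and the symbol of $D$ is injective.
Since $\int_Hd\xi\wedge d\xi\wedge\sigma=0$, the claim also shows that $\Pi d\xi=0$ forces $d\xi=0$.
This identifies the kernel. The $L^q$ theory of elliptic operators now gives
$\|\xi\|_{W^{1,q}}\le C\|D\xi\|_{L^q}$ for $\xi$ orthogonal to the kernel.
Applying this to the coexact part of a 1-form gives (\ref{ambient}).
\end{proof}

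\subsection{Deformations}

The following argument is modelled on McLean's for coassociative submanifolds \cite{McLean}.

\begin{prop}\label{stability}
Let $\varphi'$ be a closed $G_2$-structure on a fixed neighbourhood of $H$, and let $\sigma'$ be a
smooth closed $2$-form on $H$, such that $[\sigma']\cup[\varphi'|_H]=0$.
If $(\varphi',\sigma')$ is sufficiently $C^3$-close to $(\varphi,\sigma)$, there is a smooth embedding
$f:H\to Y$ such that $f_*\sigma'$ is an almost K\"ahler form on the hypersurface $f(H)$ with respect to
$\varphi'$. As $(\varphi',\sigma')\to(\varphi,\sigma)$, the map $f$ tends to the inclusion in $C^1$.
\end{prop}

\begin{proof}
Let $\mathcal{A}^j$ be the space of 1-forms on $H$ of class $C^{j,1/2}$ which are orthogonal to the
harmonic forms, and let ${\rm pr}$ be the $L^2$ projection onto it.
For small $\xi\in\mathcal{A}^2$, set $f_\xi=\exp(\Pi d\xi):H\to Y$ and
\begin{align*}
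G(\xi,\varphi',\sigma')={\rm pr}\left(*^{-1}(f_\xi^*\varphi'\wedge\sigma')\right)+dd^*\xi\ \in\mathcal{A}^0 .
\end{align*}
Here $\exp$, $\Pi$ and the Hodge star of $H$ are those defined by $(\varphi,\sigma)$.
The map $G$ is $C^1$ when $\varphi'$ and $\sigma'$ range over all $C^3$ forms, and $G(0,\varphi,\sigma)=0$.
By Cartan's formula, its derivative in $\xi$ at this point is
$*^{-1}d(\kappa_{\Pi d\xi}\wedge\sigma)+dd^*\xi$. This equals $D^*D\xi$, because
\[
\int_H\xi'\wedge d(\kappa_v\wedge\sigma)=\int_Hd\xi'\wedge\kappa_v\wedge\sigma=\int_Hg(\Pi d\xi',v)\,\vol_H .
\]
By Lemma \ref{elliptic}, $D^*D:\mathcal{A}^2\to\mathcal{A}^0$ is an isomorphism.
The implicit function theorem gives a solution $\xi$ of $G=0$, which tends to $0$ as
$(\varphi',\sigma')\to(\varphi,\sigma)$.

Under our hypotheses $f_\xi^*\varphi'\wedge\sigma'$ is exact. Hence ${\rm pr}$ may be omitted from $G$,
and the two terms of $G$ are coexact and exact respectively. So both vanish.
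Moreover $\xi$ is a $C^{2,1/2}$ solution of a second order elliptic system with smooth coefficients, and
is therefore smooth. Put $f=f_\xi$. The equation $f^*\varphi'\wedge\sigma'=0$ says that $\sigma'$ has type
$(1,1)$ for the new almost complex structure. That structure is $C^0$-close to $J$, so $\sigma'$ is
positive.
\end{proof}

\section{Geometry of Donaldson divisors}

\subsection{Rescaling}\label{sec rescale}

Let $(H,\sigma)$ be polarized, let $s$ be as in Theorem \ref{don}, and set $Z=s^{-1}(0)$ and $R=\sqrt k$.
In Sections 4 and 5 and in the appendices, we replace $\varphi$, $g$, $\sigma$ by $R^3\varphi$, $R^2g$,
$R^2\sigma$ without changing the notation. All statements are made for sufficiently large $k$.
The letter $C$ denotes constants independent of $k$ and of any base point.

After rescaling, the tensors $\varphi,\nu,J,\sigma$ are bounded. Their covariant derivatives of each
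positive order are $O(R^{-1})$ along $H$, as are the curvature of $Y$ near $H$ and its derivatives.
The volume of $H$ is $O(R^6)$, and (\ref{ambient}) holds with an unchanged constant.
Let $B_r(x)$ be the open ball in $H$ with centre $x$ and radius $r$, and set $Z_r(x)=Z\cap B_r(x)$.
The volume of $B_r(x)$ is comparable to $r^6$ for $r\le R$.
Theorem \ref{don} and the implicit function theorem have the following consequences.

\begin{itemize}
\item[(Z1)] There is $r_0>0$ such that, for $x\in Z$, the set $Z_{r_0}(x)$ is a graph over a domain of
$T_xZ$ in normal coordinates, with uniform bounds on all derivatives. In particular, $Z$ has bounded
geometry, it has a tubular neighbourhood of uniform radius in $Y$, and $\vol\,Z_r(x)\le Cr^6$ for
$x\in H$ and $r\geq1$.
\item[(Z2)] The 3-form $\rho|_Z$ and the bundle map $E|_Z\ni v\mapsto(\kappa_v|_Z)^-$ are $O(R^{-1})$ in
every $C^j$ norm.
\item[(Z3)] $\int_{B_1(x)}|s|^{-1}\le C$ for all $x\in H$.
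\end{itemize}

For (Z2), note that $TZ=\ker\nabla s$ differs from the field of complex planes $\ker\partial s$ by
$O(R^{-1})$ in every $C^j$ norm, and apply Lemma \ref{linear}.
For (Z3), note that near a point where $|s|\le\eta$, the two real components of $s$ in a unitary frame
are part of a coordinate system with uniform bounds.

\subsection{The Poincar\'e--Lelong formula}

Define a real 1-form $a$ on $H-Z$ by
\begin{align}\label{def a}
\nabla s/s=d\log|s|+2\pi i\,a .
\end{align}
Then $|a|\le C/|s|$ and $da=-\sigma$ on $H-Z$. As in \cite{Donaldson}, Stokes' theorem outside a
shrinking tube around $Z$ gives
\begin{align}\label{PL}
\int_Z\Theta=\int_H\sigma\wedge\Theta+\int_Ha\wedge d\Theta\qquad\mbox{for all }\Theta\in\Omega^4(H).
\end{align}

\begin{lem}\label{ambient error}
For every $\xi\in\Omega^1(H)$, we have
$\left|\int_Z\xi\wedge\rho\right|\le CR^{-1}\int_H|d\xi|\,|s|^{-1}$.
\end{lem}

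\begin{proof}
Since $\sigma\wedge\rho=0$ and $d\rho=0$, formula (\ref{PL}) gives
$\int_Z\xi\wedge\rho=\int_Ha\wedge\rho\wedge d\xi$.
We have $\nabla s\wedge\Omega=\bar\partial s\wedge\Omega$. Dividing by $s$ and taking imaginary parts gives
\[
d\log|s|\wedge\hat\rho+2\pi\,a\wedge\rho=O(R^{-1}|s|^{-1}).
\]
It remains to estimate
\[
\int_Hd\log|s|\wedge\hat\rho\wedge d\xi=-\int_H\log|s|\;d\hat\rho\wedge d\xi ,
\]
where we used $\log|s|\in W^{1,1}$. Since $d\hat\rho=O(R^{-1})$ and $\bigl|\log|s|\bigr|\le C/|s|$,
the lemma follows.
\end{proof}

\subsection{A local Lefschetz theorem}

\begin{lem}\label{lefschetz}
For each $r\geq1$ there is $r'\geq r$ such that the following hold for all large $k$ and all $x\in H$.
The set $Z_{r'}(x)$ is non-empty, any two points of $Z_r(x)$ are joined by a path in $Z_{r'}(x)$, and
every loop in $Z_r(x)$ is contractible in $Z_{r'}(x)$.
\end{lem}

We postpone the proof to Appendix \ref{app lefschetz}, and first deduce two Poincar\'e inequalities.

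\begin{lem}\label{poincare}
For each $r\geq1$ there are $r''\geq r$ and $C$ such that the following hold for all large $k$ and all
$x\in H$.
\begin{enumerate}
\item For a smooth function $u$ on $Z_{r''}(x)$, there is $c\in\mathbb{R}$ with
\[
\|u-c\|_{L^2(Z_r(x))}\le C\|du\|_{L^2(Z_{r''}(x))}.
\]
\item For a smooth $1$-form $\lambda$ on $Z_{r''}(x)$, there is a smooth function $u$ on $Z_r(x)$ with
\[
\|\lambda-du\|_{L^2(Z_r(x))}\le C\|d\lambda\|_{L^2(Z_{r''}(x))}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $r''=r'+2$. It is enough to show that any sequence $k_n\to\infty$, $x_n\in H$ has a subsequence along
which the inequalities hold with one constant.
By (Z1), we may assume that the sets $Z_{r''}(x_n)$ converge smoothly, in normal coordinates, to a properly
embedded submanifold of a Euclidean ball. Choose $t\in(r',r'+1)$ such that the limit is transverse to the
sphere of radius $t$. Then $X_n=Z\cap\overline{B_t(x_n)}$ are compact Riemannian manifolds with boundary
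which converge smoothly.

By Hodge theory on a compact manifold with boundary, every smooth form $\mu$ on $X_n$ differs from a
smooth closed form by at most $C\|d\mu\|_{L^2}$ in $L^2$. The constant is uniform because the $X_n$
converge. By Lemma \ref{lefschetz}, a closed 0-form on $X_n$ is constant on $Z_r(x_n)$, and a closed
1-form on $X_n$ is exact on $Z_r(x_n)$.
\end{proof}

\subsection{Extension of 1-forms}

The next proof is a quantitative version of Weil's \v{C}ech--de Rham argument \cite{Weil}.

\begin{prop}\label{extension}
There are constants $r_*\geq1$ and $C$ such that every $\lambda\in\Omega^1(Z)$ can be written as
\begin{align*}
\lambda=\xi|_Z+du+e,\qquad \xi\in\Omega^1(H),\quad u\in C^\infty(Z),\quad e\in\Omega^1(Z),
\end{align*}
where, for all $x\in H$,
\begin{align}\label{ext est}
\sup_{B_1(x)}|d\xi|+\|e\|_{L^2(Z_1(x))}\le C\,m(x),\qquad m(x):=\|d\lambda\|_{L^2(Z_{r_*}(x))}.
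\end{align}
\end{prop}

\begin{proof}
Let $\{x_i\}$ be a maximal 1-separated subset of $H$. Let $\{\chi_i\}$ be a partition of unity with
$\chi_i$ supported in $B_2(x_i)$ and $|d\chi_i|\le C$.
By Lemma \ref{lefschetz} and (Z1), there is $r\geq1$ such that $\vol\,Z_r(x)\geq1/C$ for all $x\in H$.
Let $\hat r=(r+3)''$ be the radius given by Lemma \ref{poincare} for $r+3$, and put
$r_*=(\hat r+6)''+3$.

Choose functions $u_i$ on $Z_{\hat r+6}(x_i)$ by applying part 2 of Lemma \ref{poincare} to $\lambda$.
If $i<j$ and ${\rm dist}(x_i,x_j)<6$, then $u_i-u_j$ is defined on $Z_{\hat r}(x_i)$.
Let $c_{ij}$ be the constant which part 1 provides for this function on $Z_{r+3}(x_i)$.
Put $c_{ji}=-c_{ij}$, and put $c_{ij}=0$ for all remaining pairs.

Fix $x\in H$. Only the boundedly many indices with ${\rm dist}(x,x_i)<3$ contribute on $B_1(x)$.
For such indices $i,j,l$, we have
\[
\|\lambda-du_i\|_{L^2(Z_r(x))}+\|u_i-u_j-c_{ij}\|_{L^2(Z_r(x))}\le Cm(x).
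\]
Summing cyclically and using the lower volume bound, we get $|c_{ij}+c_{jl}+c_{li}|\le Cm(x)$.
Now set
\[
u=\sum_i\chi_iu_i,\qquad \xi=-\sum_{i,j}c_{ij}\,\chi_j\,d\chi_i,\qquad e=\lambda-du-\xi|_Z .
\]
Since $\sum\chi_j=1$ and $\sum d\chi_i=0$, on $B_1(x)$ we have
\begin{align*}
e&=\sum_i\chi_i(\lambda-du_i)-\sum_{i,j}(u_i-u_j-c_{ij})\,\chi_j\,d\chi_i,\\
d\xi&=-\sum_{i,j}(c_{ij}+c_{jl}+c_{li})\,d\chi_j\wedge d\chi_i ,
\end{align*}
where $l$ is any one of the contributing indices. This proves (\ref{ext est}).
\end{proof}

\section{Construction of coassociative submanifolds}

\subsection{Norms and smoothing}

From now on $q=8/7$, so that the conjugate exponent is $8$. What matters is that $8>\dim H$.
For $\ell\geq1$ and a form $F$ on $Z$, set
\begin{align*}
\am{F}_\ell=\left(\int_H\Bigl(\ell^{-6}\int_{Z_\ell(x)}|F|^2\Bigr)^{q/2}dx\right)^{1/q},
\qquad \am{F}=\am{F}_1 .
\end{align*}
For a function $G$ on $H$, define $\am{G}_\ell$ in the same way, with $B_\ell(x)$ in place of $Z_\ell(x)$.
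The following hold for $k$ large in terms of $\ell$, with constants independent of $\ell$.

\begin{itemize}
\item[(N1)] For fixed $b\geq1$, the norms $\am{\cdot}_\ell$ and $\am{\cdot}_{b\ell}$ are equivalent.
\item[(N2)] $\|G\|_{L^q(H)}\le C\am{G}_\ell$.
\item[(N3)] If $r$ is fixed and $G(x)=\|F\|_{L^2(Z_r(x))}$, then $\am{G}_\ell\le C\am{F}_\ell$.
\end{itemize}

Indeed, covering $B_{b\ell}(x)$ by boundedly many balls of radius $\ell/2$ shows that any measure $\mu$ on
$H$ satisfies
\[
\mu(B_{b\ell}(x))^{q/2}\le C\ell^{-6}\int_{B_{(b+1)\ell}(x)}\mu(B_\ell(y))^{q/2}\,dy .
\]
Integrating in $x$ gives (N1). Property (N2) follows from Fubini's theorem and H\"older's inequality,
since $q\le2$. Property (N3) follows from (N1) and
$\int_{B_\ell(x)}G^2\le C\int_{Z_{\ell+r}(x)}|F|^2$.

We also need to smooth forms on $H$ at a given scale $h$. The next lemma is proved in
Appendix \ref{app smoothing}.

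\begin{lem}\label{smoothing}
Let $h\geq1$, and let $k$ be large in terms of $h$. There are linear operators
$S:\Omega^j(H)\to\Omega^j(H)$ and $K:\Omega^2(H)\to\Omega^1(H)$, and smooth functions $p_x\geq0$ for
$x\in H$, with the following properties. The constants do not depend on $h$.
\begin{enumerate}
\item $p_x$ is supported in $B_{Ch}(x)$, and $p_x\le Ch^{-6}$, $|dp_x|\le Ch^{-7}$.
The operator $S$ commutes with $d$, and $|SF|(x)\le C\int_Hp_x|F|$.
\item If $F$ is a closed $2$-form, then $F-S^2F=dKF$. The function $|KF|$ is at most $Ch$ times an average
of functions $|F|\circ\Psi$, where the $\Psi$ are $4$-bi-Lipschitz diffeomorphisms of $H$ moving each point
by at most $Ch$.
\item Extend a unit vector $v\in E_x$ by parallel transport along radial geodesics of $H$.
Then every $2$-form $F$ satisfies
\[
\left|g\bigl((\Pi SF)(x),v\bigr)-\int_Hp_x\,F\wedge\kappa_v\wedge\sigma\right|\le ChR^{-1}\int_Hp_x|F| .
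\]
\end{enumerate}
\end{lem}

\subsection{The uniform estimate}

\begin{prop}\label{key}
There is a constant $C$ such that, for all large $k$,
\begin{align*}
\am{d\lambda}\le C\am{d^+\lambda}\qquad\mbox{for all }\lambda\in\Omega^1(Z).
\end{align*}
\end{prop}

\begin{proof}
We use two scales $1\le h\le\ell$, to be fixed at the end. Until then, the constants are independent of
$h$ and $\ell$, and $k$ is large in terms of $\ell$. In particular, $R\geq h^2$.
Write $\lambda=\xi|_Z+du+e$ as in Proposition \ref{extension}, and set
\[
A=\am{d\lambda}_\ell,\qquad A^+=\am{d^+\lambda}_\ell,\qquad m^+(x)=\|d^+\lambda\|_{L^2(Z_1(x))}.
\]
By (N2) and (N3),
\begin{align}\label{m bounds}
\|m\|_{L^q}+\am{m}_\ell\le CA,\qquad \|m^+\|_{L^q}\le CA^+ .
\end{align}

\underline{Step 1.} We estimate the smoothed form $dS^2\xi$ by means of the elliptic estimate on $H$.

Let $x$ and $v$ be as in part 3 of Lemma \ref{smoothing}, and put $\gamma=p_x\kappa_v$.
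Since $\nabla\kappa_v=O(R^{-1})$ on the support of $p_x$, we have $|\gamma|\le Ch^{-6}$ and
$|d\gamma|\le Ch^{-7}$. Apply (\ref{PL}) to $\Theta=d\xi\wedge\gamma$, and use $d\xi|_Z=d\lambda-de$.
This gives
\begin{align*}
\int_Hd\xi\wedge\gamma\wedge\sigma
=\int_Zd\lambda\wedge\gamma-\int_Ze\wedge d\gamma-\int_Ha\wedge d\xi\wedge d\gamma .
\end{align*}
By (Z2), $\gamma|_Z$ is self-dual up to an error $O(h^{-6}R^{-1})$, and so
\[
|d\lambda\wedge\gamma|\le Ch^{-6}\bigl(|d^+\lambda|+R^{-1}|d\lambda|\bigr)\qquad\mbox{on }Z.
\]
By (\ref{ext est}), (Z1) and (Z3), for every $y\in H$ we have
\[
\int_{Z_1(y)}|d^+\lambda|\le Cm^+(y),\qquad
\int_{Z_1(y)}\bigl(|d\lambda|+|e|\bigr)+\int_{B_1(y)}|a|\,|d\xi|\le Cm(y).
\]
We integrate these bounds over $y\in B_{Ch}(x)$ and use part 3 of Lemma \ref{smoothing} with $F=d\xi$.
Since $hR^{-1}\le h^{-1}$ and $v$ is arbitrary, we obtain
\begin{align*}
|\Pi dS\xi|(x)\le Ch^{-6}\int_{B_{Ch}(x)}\bigl(m^++h^{-1}m\bigr).
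\end{align*}
Averaging over balls of a fixed radius is bounded on $L^q(H)$. Thus (\ref{ambient}) and (\ref{m bounds})
give
\[
\|dS\xi\|_{L^q(H)}\le C(A^++h^{-1}A).
\]
By part 1 of Lemma \ref{smoothing},
$\sup_{B_\ell(x)}|dS^2\xi|\le Ch^{-6}\int_{B_{C\ell}(x)}|dS\xi|$.
Since $\vol\,Z_\ell(x)\le C\ell^6$, we conclude that
\begin{align}\label{step1}
A':=\am{\,dS^2\xi|_Z\,}_\ell\le C(\ell/h)^6\,(A^++h^{-1}A).
\end{align}

\underline{Step 2.} We find a controlled primitive of the remaining part of $d\lambda$.

Set $\mu=e+(Kd\xi)|_Z$, so that $d\mu=d\lambda-dS^2\xi|_Z$.
By (\ref{ext est}), we have $\int_{Z_\ell(x)}|e|^2\le C\int_{B_{2\ell}(x)}m^2$.
Let $\Psi$ be as in part 2 of Lemma \ref{smoothing}. If ${\rm dist}(y,y')<1/4$, then (\ref{ext est}) gives
$|d\xi|(\Psi(y))\le Cm(\Psi(y'))$. Averaging over $y'$ and using (Z1), we obtain
\[
\int_{Z_\ell(x)}|d\xi|^2\circ\Psi\le C\int_{B_{2\ell}(x)}m^2\circ\Psi\le C\int_{B_{C\ell}(x)}m^2 .
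\]
Minkowski's inequality, (N1) and (\ref{m bounds}) now give
\begin{align}\label{step2}
\am{\mu}_\ell\le ChA .
\end{align}

\underline{Step 3.} We estimate $d\mu$ by integration by parts on $Z$.

Let $\zeta$ be a cut-off function on $H$ which equals $1$ on $B_\ell(x)$, is supported in $B_{2\ell}(x)$,
and satisfies $0\le\zeta\le1$ and $|d\zeta|\le C/\ell$.
Since $d\mu\wedge d\mu=(|d^+\mu|^2-|d^-\mu|^2)\vol_Z$, Stokes' theorem gives
\[
\int_Z\zeta^2|d\mu|^2=2\int_Z\zeta^2|d^+\mu|^2+2\int_Z\zeta\,d\zeta\wedge\mu\wedge d\mu .
\]
By the Cauchy--Schwarz inequality,
$\int_{Z_\ell(x)}|d\mu|^2\le C\int_{Z_{2\ell}(x)}(|d^+\mu|^2+\ell^{-2}|\mu|^2)$.
Hence (N1) and (\ref{step2}) give
\[
\am{d\mu}_\ell\le C\am{d^+\mu}_\ell+C\ell^{-1}\am{\mu}_\ell\le C\bigl(A^++A'+(h/\ell)A\bigr).
\]
Since $A\le\am{d\mu}_\ell+A'$, it follows from (\ref{step1}) that
\begin{align*}
A\le C(\ell/h)^6A^++C\bigl((\ell/h)^6h^{-1}+h/\ell\bigr)A .
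\end{align*}
Take $h=M^7$ and $\ell=M^8$. The coefficient of $A$ on the right is then $2C/M$. We fix $M$, independently
of $k$, so that it is at most $1/2$. Then $\am{d\lambda}_\ell\le2CM^6\am{d^+\lambda}_\ell$.
As $\ell$ is now fixed, (N1) completes the proof.
\end{proof}

\subsection{The linearized equation}

By (Z1), we can cover $Z$ by at most $CR^6$ intrinsic geodesic balls $U_i$ of one small fixed radius,
such that the concentric balls of half the radius still cover $Z$, and the concentric balls $U_i'$ of twice
the radius are uniform coordinate charts with bounded overlap. For a form $F$ on $Z$, set
\[
\|F\|_{(j)}=\Bigl(\sum_i\|F\|^8_{C^{j,1/2}(U_i)}\Bigr)^{1/8}\qquad(j=0,1).
\]
Using $U_i'$ instead of $U_i$ gives a uniformly equivalent norm, and $\|\cdot\|_{(j)}$ controls the
$C^{j,1/2}$ norm on every chart.
The norm $\am{F}$ is uniformly equivalent to $(\sum_i\|F\|^q_{L^2(U_i)})^{1/q}$. Its dual under the $L^2$
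pairing is therefore uniformly equivalent to $(\sum_i\|F\|^8_{L^2(U_i')})^{1/8}$.

For $\psi\in\Omega^3(Z)$, define
\begin{align*}
\|\psi\|_*=\|\psi\|_{(0)}+\sup\left\{\int_Z\lambda\wedge\psi\ ;\ \lambda\in\Omega^1(Z),\ \am{d\lambda}\le1\right\}
\in[0,\infty].
\end{align*}
By Stokes' theorem and duality, every $\beta\in\Omega^2(Z)$ satisfies
\begin{align}\label{primitive}
\|d\beta\|_*\le\|d\beta\|_{(0)}+C\|\beta\|_{(0)} .
\end{align}

\begin{lem}\label{error}
We have $\|\rho|_Z\|_*\le CR^{-1/4}$.
\end{lem}

\begin{proof}
By (Z2), $\|\rho|_Z\|_{(0)}\le CR^{-1}R^{6/8}=CR^{-1/4}$.
Decompose $\lambda$ as in Proposition \ref{extension}. We have $\int_Zdu\wedge\rho=0$.
We estimate $\int_Ze\wedge\rho$ by (Z2), and $\int_Z\xi\wedge\rho$ by Lemma \ref{ambient error} and (Z3).
With (\ref{ext est}), this gives
\[
\left|\int_Z\lambda\wedge\rho\right|\le CR^{-1}\int_Hm\le CR^{-1}(\vol\,H)^{1/8}\|m\|_{L^q}
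\le CR^{-1/4}\am{d\lambda}. \qedhere
\]
\end{proof}

\begin{lem}\label{solve}
If $\psi\in\Omega^3(Z)$ and $\|\psi\|_*<\infty$, there is a smooth self-dual $2$-form $\alpha$ on $Z$ such that
$d\alpha=\psi$ and $\|\alpha\|_{(1)}\le C\|\psi\|_*$.
\end{lem}

\begin{proof}
By Proposition \ref{key}, $|\int_Z\lambda\wedge\psi|\le C\|\psi\|_*\am{d^+\lambda}$ for all $\lambda$.
So $d^+\lambda\mapsto\int_Z\lambda\wedge\psi$ is a well-defined bounded functional.
By the Hahn--Banach theorem, there is a self-dual $L^2$ form $\alpha$ with
\[
\int_Zd\lambda\wedge\alpha=\int_Z\lambda\wedge\psi\quad\mbox{for all }\lambda,\qquad
\Bigl(\sum_i\|\alpha\|^8_{L^2(U_i')}\Bigr)^{1/8}\le C\|\psi\|_* .
\]
Thus $d\alpha=\psi$ and $d^*\alpha=-*\psi$ weakly, and $\alpha$ is smooth.
The interior Schauder estimate for $d+d^*$ gives
\[
\|\alpha\|_{C^{1,1/2}(U_i)}\le C\bigl(\|\psi\|_{C^{0,1/2}(U_i')}+\|\alpha\|_{L^2(U_i')}\bigr).
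\]
Summing the eighth powers proves the lemma.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{linear} and the proof of (Z2), each $\alpha\in\Lambda^2_+T^*Z$ determines a unique vector
$v(\alpha)$, normal to $Z$ in $Y$, such that $(\kappa_{v(\alpha)}|_Z)^+=\alpha$.
The bundle map $\alpha\mapsto v(\alpha)$ is uniformly bounded, with all its derivatives.
For a small self-dual form $\alpha$, set $f_\alpha=\exp v(\alpha):Z\to Y$ and $P(\alpha)=f_\alpha^*\varphi$.
Since $\varphi$ is closed, the homotopy formula gives
\begin{align}\label{expand}
P(\alpha)=\rho|_Z+d\alpha+dQ(\alpha),\qquad
Q(\alpha)=\int_0^1f_{t\alpha}^*\bigl(i(\partial_tf_{t\alpha})\varphi\bigr)\,dt-\alpha .
\end{align}

In each chart $U_i'$, the form $Q(\alpha)$ is a smooth function of the point and of $(\alpha,\nabla\alpha)$,
with uniformly bounded derivatives, which vanishes when $(\alpha,\nabla\alpha)=0$.
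The same is true of $dQ(\alpha)=P(\alpha)-P(0)-d\alpha$; in particular, no second derivatives of $\alpha$ occur.
The linear parts of these two functions are $(\kappa_{v(\alpha)}|_Z)^-$ and its exterior derivative.
Their coefficients are $O(R^{-1})$ by (Z2). Applying Taylor's formula in each chart, summing over the charts
and using (\ref{primitive}), we obtain
\begin{align}\label{quadratic}
\|dQ(\alpha)-dQ(\alpha')\|_*\le C\bigl(R^{-1}+\|\alpha\|_{(1)}+\|\alpha'\|_{(1)}\bigr)\|\alpha-\alpha'\|_{(1)}
\end{align}
whenever $\|\alpha\|_{(1)}$ and $\|\alpha'\|_{(1)}$ are less than a fixed small constant.

We now use the iteration of Graves \cite{Graves}. Put $\alpha_0=0$. Given $\alpha_n$, choose a smooth
self-dual form $\alpha_{n+1}$ by Lemma \ref{solve} so that
\[
d(\alpha_{n+1}-\alpha_n)=-P(\alpha_n),\qquad\|\alpha_{n+1}-\alpha_n\|_{(1)}\le C\|P(\alpha_n)\|_* .
\]
Then $P(\alpha_{n+1})=dQ(\alpha_{n+1})-dQ(\alpha_n)$ by (\ref{expand}).
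For large $k$, Lemma \ref{error} and (\ref{quadratic}) show inductively that
$\|P(\alpha_n)\|_*\le2^{-n}\|\rho|_Z\|_*$ and $\|\alpha_n\|_{(1)}\le CR^{-1/4}$.
Hence $\alpha_n$ converges in $C^{1,1/2}$ to a form $\alpha$ with
\begin{align}\label{solution}
P(\alpha)=0,\qquad\|\alpha\|_{(1)}\le CR^{-1/4}.
\end{align}
The linearization of the first order system $P=0$ at $\alpha$ is close to $d$ acting on self-dual forms,
so it has injective symbol. Schauder estimates for difference quotients show that $\alpha$ is smooth.
By (Z1), each $f_{t\alpha}$ with $0\le t\le1$ is an embedding. Therefore $N_k=f_\alpha(Z)$ is a compact
embedded coassociative submanifold isotopic to $Z$.

We check property 1, returning to the original scale. Connectedness and the statement about $\pi_1$ were
recalled after Theorem \ref{don}. Since $c_1(H)=0$, adjunction gives $c_1(Z)=-k[\sigma]$ and
$c_2(Z)=c_2(H)+k^2[\sigma]^2$ on $Z$. Substituting these into
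\[
\tfrac12\bigl(1-b_1(Z)+b_+(Z)\bigr)=\tfrac1{12}\int_Z\bigl(c_1(Z)^2+c_2(Z)\bigr)
\]
gives (\ref{bplus}).

Finally we check property 2. In the original metric, Lemma \ref{lefschetz} shows that every point of $H$
lies within $Ck^{-1/2}$ of $Z$. By (\ref{solution}), $f_\alpha$ moves points by at most $Ck^{-5/8}$.
This gives the bound on the Hausdorff distance.
As $\vol\,Z\le Ck$, the isotopy from $Z$ to $N_k$ sweeps out a 5-chain of volume at most $Ck^{3/8}$.
Also $\int_H|a|\le Ck^{1/2}$ in the original metric, by (Z3).
Stokes' theorem and (\ref{PL}) now give
\[
\left|\int_{N_k}\Theta-k\int_H\sigma\wedge\Theta\right|\le C(k^{3/8}+k^{1/2})\sup|d\Theta| . \qedhere
\]
\end{proof}

\begin{rem}
The local shape of $N_k$ can be prescribed. Let $x\in H$, and let $p$ be a complex polynomial on $(T_xH,J)$
which has $0$ as a regular value. By \cite[Theorem 1.1 and Lemma 2.3]{Auroux}, for any $\delta>0$ the section
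$s$ can be chosen $\delta$-close in $C^1$ to the product of $p$ with a peak section at $x$.
Let $\delta\to0$, and for each $\delta$ take $k$ sufficiently large. By (\ref{solution}), the dilations of $N_k$
by $\sqrt k$ about $x$ converge locally in $C^1$ to $\{p=0\}$.
For $p=z_1^2+z_2^2+z_3^2-1$, the limit is the smoothing $TS^2$ of the cone over ${\rm SO}(3)$.
This is the cone which models the singular examples in \cite[Theorem 1.4]{Kawai}.
\end{rem}

\section{Applications}

\subsection{Twisted connected sums}

We recall what we need about the construction; see \cite[Theorem 5.34]{Kovalev}, \cite[Section 3]{CHNP}
and \cite[Section 2]{CGN}. We follow the notation of \cite{CGN}.
The manifold $Y_T$ is the union of two compact pieces $M_\pm$ along their common boundary
$X=T^2\times\Sigma$, where $\Sigma$ is a $K3$ surface. Up to diffeomorphism, this decomposition does not
depend on $T$. Each $M_\pm$ is a truncation of $(V_\pm\times S^1)/\Gamma_\pm$, where $V_\pm$ is an
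asymptotically cylindrical Calabi--Yau 3-fold and $\Gamma_\pm$ is a finite cyclic group acting freely.
For an ordinary twisted connected sum, $\Gamma_\pm$ is trivial.

On the end of $V_\pm$, the $\Gamma_\pm$-invariant holomorphic volume form $\Omega_\pm$ differs by an exact
form from
\[
(du_\pm-i\,dt_\pm)\wedge(\omega^J_\pm+i\omega^K_\pm).
\]
Here $(\omega^I_\pm,\omega^J_\pm,\omega^K_\pm)$ are hyperk\"ahler triples on $\Sigma$, and $(u_\pm,v_\pm)$ are
flat coordinates on $T^2$. The twisting in the gluing makes $du_+$ and $du_-$ linearly independent.
On a collar $(-1,1)\times X$, the torsion-free structures $\varphi_T$ converge smoothly as $T\to\infty$ to a
product structure
\[
\varphi_\infty=dt\wedge\omega+\rho,\qquad\omega=\pm(\omega^K_\pm+du_\pm\wedge dv_\pm).
\]

\begin{proof}[Proof of Theorem \ref{tcs}]
Let $W\subset H^3(X;\mathbb{R})$ be the image of $H^3(Y_T;\mathbb{R})$. We claim that $[\omega]\cup W=0$.
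The form $\mathrm{Im}\,\Omega_\pm$ defines a closed 3-form on $M_\pm$, whose restriction to $X$ is cohomologous
to $\pm du_\pm\wedge\omega$. By Stokes' theorem on $M_\pm$,
\[
\int_X[du_\pm]\cup[\omega]\cup c=0\qquad\mbox{for all }c\in W.
\]
Since $[du_+]$ and $[du_-]$ span $H^1(X;\mathbb{R})$, the claim follows from Poincar\'e duality.

The subspace $W$ is defined over $\mathbb{Q}$, and hence so is its annihilator in $H^2(X;\mathbb{R})$.
Thus there are closed forms $\sigma'$, arbitrarily $C^3$-close to $\omega$, whose classes are rational and
annihilate $W$. The form $\omega$ is an almost K\"ahler form on $\{0\}\times X$ with respect to $\varphi_\infty$.
Apply Proposition \ref{stability} to $(\varphi_\infty,\omega)$, with one such $\sigma'$ sufficiently close to
$\omega$. If $T$ is large and $\varphi'$ is a closed $G_2$-structure on $Y_T$ close to $\varphi_T$, then $\varphi'$ is
close to $\varphi_\infty$ on the collar, and $[\varphi'|_X]\in W$.
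So $(Y_T,\varphi')$ contains a hypersurface $H$ which is polarized by a multiple $\sigma$ of $f_*\sigma'$.

Theorem \ref{main} now gives the submanifolds $N_k$. By (\ref{bplus}), $b_+(N_k)$ is strictly increasing for
large $k$. If $\varphi'$ is torsion-free, then $\vol\,N_k=k\int_H\sigma\wedge*\varphi'$, which tends to infinity.
\end{proof}

When the cross-section of a neck has $b_1=0$, its fifth cohomology group vanishes. The condition in
Proposition \ref{stability} is then automatic, and the same argument gives the following.

\begin{cor}
Let $(X,\omega,\Omega)$ be a compact connected Calabi--Yau $3$-fold with $b_1(X)=0$.
Every closed $G_2$-structure on $(-1,1)\times X$ which is sufficiently $C^3$-close to
$dt\wedge\omega+\mathrm{Re}\,\Omega$ admits infinitely many pairwise non-homeomorphic compact connected embedded
coassociative submanifolds. They can be taken simply connected if $X$ is simply connected.
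\end{cor}

\subsection{Limit currents}

\begin{proof}[Proof of Theorem \ref{limits}]
Assume 2. Choose closed forms $\sigma_j\to\sigma$ in $C^3$ with $[\sigma_j]\in\NS(H)$.
Proposition \ref{stability}, with $\varphi'=\varphi$, gives embeddings $f_j$ tending to the inclusion in $C^1$,
such that $f_j(H)$ is polarized by $n_j(f_j)_*\sigma_j$ for some positive integer $n_j$.
Apply Theorem \ref{main} to this hypersurface, with $k=k_j$ so large that the quantity $Ck^{-1/2}$ in
property 2 is less than $1/j$. The resulting submanifolds satisfy 1, with $c_j=1/(n_jk_j)$.

Assume 1. A limit of cycles is a cycle, so $d\sigma=0$.
For large $j$, the submanifold $N_j$ lies in a tubular neighbourhood of $H$ and defines a class in
$H_4(H;\mathbb{Q})$. Since $\int_{N_j}\theta\wedge\varphi=0$ for every closed 1-form $\theta$ on this
neighbourhood, the Poincar\'e dual of that class lies in $\NS(H)$.
Hence $[\sigma]$ lies in the real span of $\NS(H)$.

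It remains to prove positivity. The numbers $c_j\vol\,N_j=c_j\int_{N_j}*\varphi$ are bounded.
Lift the measures $c_j\vol_{N_j}$ to the bundle of coassociative planes. A subsequence converges to a measure
$\mu$ lying over $H$, and
\[
\int_H\sigma\wedge\Theta=\int\Theta(P)\,d\mu(P)\qquad\mbox{for all }\Theta,
\]
where a plane $P$ is identified with its unit 4-vector.
Along $H$, consider $\Theta=*\varphi-\frac12(i(\nu)\varphi)^2$. This form restricts to zero on $H$.
By Wirtinger's inequality, it is non-negative on coassociative planes, and it vanishes only on the complex
planes of $TH$. So $\mu$ is concentrated on these complex planes.
Therefore $\int_H\sigma\wedge\Theta$ vanishes for $\Theta$ of type $(3,1)+(1,3)$, and it is non-negative
whenever $\Theta$ is non-negative on complex planes. Thus $\sigma$ is a semipositive $(1,1)$-form.
Being nondegenerate, it is positive.
\end{proof}

\subsection{The Bryant--Salamon structures}\label{sec BS}

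Let $M$ be a compact connected oriented 4-manifold of constant curvature $\epsilon=\pm1$.
On $\Lambda^2_-M$, let $\tau$ be the tautological 2-form, $r$ the fibre radius and $\vol_{\mathcal V}$ the vertical
volume form, normalized as in \cite[Section 3]{Kawai}. Set $w=(1+\epsilon r^2)^{1/4}$.
Bryant and Salamon \cite{BS} showed that
\[
\varphi=2w\,d\tau+w^{-3}\vol_{\mathcal V}
\]
is a torsion-free $G_2$-structure on the region $\{1+\epsilon r^2>0\}$, with metric
$2w^2g_{\mathcal H}+w^{-2}g_{\mathcal V}$.

Let $H$ be a level set of $r$ in this region with $r>0$, and put $\beta=i(\partial_r)\vol_{\mathcal V}$.
With $\nu=w\,\partial_r$, we have $\omega=2w^2r^{-1}\tau+w^{-2}\beta$. Here $\tau$ is horizontal and $\beta$ is
vertical, so every combination of them with positive coefficients is a positive $(1,1)$-form.
The equation $d\varphi=0$ gives $d\beta=2w^3w'\,d\tau=\epsilon r\,d\tau$ on $H$. Hence
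\[
\sigma=\beta-\epsilon r\,\tau
\]
is closed on $H$.

If $\epsilon=-1$, then $\sigma$ is an almost K\"ahler form. It is a multiple of Reznikov's symplectic form on the
twistor space of a hyperbolic 4-manifold \cite{Reznikov,FP}, which is the curvature form of the vertical
tangent bundle. So a positive multiple of $\sigma$ is integral, and Theorem \ref{main} applies to every such
level set. In particular, compact coassociative submanifolds have dense union in this incomplete
$G_2$-manifold.

If $M=S^4$, the form $\sigma$ is indefinite. Tsai and Wang \cite{TW} proved that the zero section is the only
compact minimal 4-dimensional submanifold of $\Lambda^2_-S^4$. By Theorem \ref{main}, this manifold contains no
polarized hypersurface at all.

\appendix

\section{Smoothing operators}\label{app smoothing}

We prove Lemma \ref{smoothing} by de Rham's method of averaging over diffeomorphisms \cite{deRham}.
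Fix vector fields $V_1,\dots,V_n$ on $H$, independent of $k$, which span every tangent space.
Fix a smooth probability density $\phi$ supported in the unit ball of $\mathbb{R}^n$. For $|t|\le1$, set
$W_t=hR^{-1}\sum t_iV_i$, and let $\Phi_t$ be the time-one flow of $W_t$.
In the rescaled metric,
\begin{align}\label{W bounds}
|W_t|\le Ch,\qquad|\nabla W_t|\le ChR^{-1}.
\end{align}
So $\Phi_t$ moves points by at most $Ch$, and it is 2-bi-Lipschitz for large $k$. Define
\[
SF=\int\phi(t)\,\Phi_t^*F\,dt,\qquad
K_0F=-\int\!\!\int_0^1\phi(t)\,\Phi_{\tau t}^*\bigl(i(W_t)F\bigr)\,d\tau\,dt,\qquad K=(1+S)K_0 .
\]

Let $p_x\vol_H$ be the push-forward of $\phi(t)\,dt$ under $t\mapsto\Phi_t(x)$.
Write this map in normal coordinates at $x$ divided by $h$. As $hR^{-1}\to0$, it converges smoothly to a
surjective linear map. The convergence and the surjectivity are uniform in $x$.
This gives the support and the bounds of $p_x$. The rest of part 1 is immediate from the definition of $S$.

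If $F$ is closed, Cartan's formula gives $F-SF=dK_0F$, and hence $F-S^2F=dKF$.
The bound on $|KF|$ follows from (\ref{W bounds}), with $\Psi$ equal to a map $\Phi_t$ or to a composition of two
such maps. This proves part 2.

For part 3, put $\Theta=\kappa_v\wedge\sigma$ and write $F\wedge\Theta=G\,\vol_H$.
We have $\nabla\Theta=O(R^{-1})$ on $B_{Ch}(x)$. By (\ref{W bounds}), both $\Phi_t^*\Theta-\Theta$ and
$\Phi_t^*\vol_H-\vol_H$ are $O(hR^{-1})$ at $x$. Hence, at $x$,
\[
\Phi_t^*F\wedge\Theta=\Bigl(G(\Phi_t(x))+O(hR^{-1})\,|F|(\Phi_t(x))\Bigr)\vol_H .
\]
Integrating against $\phi(t)\,dt$ gives part 3. \qed

\section{Proof of Lemma \ref{lefschetz}}\label{app lefschetz}

We localize the Morse-theoretic proof of the Lefschetz theorem given by Bott \cite{Bott} and adapted to
symplectic divisors by Donaldson \cite{Donaldson}.
For large $k$, the ball $B_r(x)$ is contractible. So it is enough to find $r'$ with the following property:
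\begin{quote}
for $j=0,1,2$, every continuous map $\iota:D^j\to B_r(x)$ with $\iota(\partial D^j)\subset Z$ agrees on
$\partial D^j$ with a continuous map $D^j\to Z_{r'}(x)$.
\end{quote}

Fix $\varepsilon>0$ such that $2\pi\sigma(v,Jv)\geq5\varepsilon|v|^2$ for all $v\in TH$.
Let $d_x$ be the distance from $x$, and set
\[
f=-\log|s|-\varepsilon d_x^2,\qquad b=\log C_0+\varepsilon r^2 .
\]
For $0<\delta<1$, define $r_1>r$ by $\varepsilon r_1^2=b+2+\log(1/\delta)$. Fix $\delta$ so small that
$3\delta\le\eta$ and $\eta/(3\delta)>2\varepsilon r_1$. These choices do not depend on $k$ or $x$.
Consider the compact set $X=\{d_x\le r_1,\ |s|\geq\delta\}$. For large $k$, we claim that:
\begin{itemize}
\item[(a)] $f>-b-1$ on $X\cap B_r(x)$, and $f<-b-1$ on $X\cap\{d_x=r_1\}$.
\item[(b)] $g(\nabla f,\nabla|s|)<0$ on $X\cap\{|s|\le3\delta\}$.
\item[(c)] ${\rm Hess}f(v,v)+{\rm Hess}f(Jv,Jv)>0$ on $X$ for $v\neq0$.
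\end{itemize}
Statement (a) follows from the choice of $b$ and $r_1$.
Statement (b) follows from the choice of $\delta$, since $\bigl|\nabla|s|\bigr|\geq\eta$ wherever $0<|s|\le\eta$.
For (c), write $d^cu=-du\circ J$. By (\ref{def a}) and the bounds on $\bar\partial s$, we have
$d^c\log|s|=2\pi a+O(R^{-1})$ in $C^1$ on $X$. Hence $-dd^c\log|s|=2\pi\sigma+O(R^{-1})$ there.
Since $\nabla J=O(R^{-1})$ and ${\rm Hess}\,d_x^2=2g+O(R^{-1})$ on $X$, the left side of (c) is
$2\pi\sigma(v,Jv)-4\varepsilon|v|^2+O(R^{-1})|v|^2$, which is positive.

After a $C^2$-small perturbation preserving (a), (b) and (c), we may assume that $f$ is a Morse function
near $X$. Its critical points in $X$ lie in $\{|s|>3\delta\}$ by (b). They have index at most $3$ by (c),
because every real subspace of dimension $4$ in $\mathbb{C}^3$ contains a complex line.

Let $\chi$ be a smooth function which vanishes on $(-\infty,\delta]$ and is positive on $(\delta,\infty)$.
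Consider the flow of $\chi(|s|)\nabla f$. It fixes $\{|s|\le\delta\}$ pointwise and does not decrease $f$.
By (a), forward orbits starting in $B_r(x)$ remain in a compact subset of $B_{r_1}(x)$.
By (b), such an orbit cannot leave the open set $U=\{|s|<3\delta\}$ once it has entered it.
An orbit which never enters $U$ converges to a critical point.
The stable manifolds of these finitely many critical points have dimension at most $3$, and they do not meet
$U\cap B_r(x)$.

Since $j+3<6$, we can perturb $\iota$ inside $B_r(x)$, without changing it on $\partial D^j$, so that it avoids
these stable manifolds. By compactness, the flow then carries $\iota(D^j)$ into $U\cap B_{r_1}(x)$ in finite
time, while fixing $\iota(\partial D^j)$.
Finally, following the vector field $-\nabla|s|/\bigl|\nabla|s|\bigr|^2$ for time $|s|$ defines a retraction
$U\to Z$. This vector field has length at most $1/\eta$, so the retraction is continuous and moves points by at
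most $3\delta/\eta\le1$. Thus $r'=r_1+1$ has the required property. \qed

\end{document}
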